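\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[bbgreekl]{mathbbol}
\usepackage{hyperref}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{qst}[thm]{Question}

\newcommand{\prism}{\mathbbl{\Delta}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\K}{\mathrm{K}}
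\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Nyg}{\mathrm{Nyg}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\title[Sharp crystallinity for syntomic cohomology]{Sharp crystallinity for syntomic cohomology, and the even $K$-groups of finite chain rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hahn, Levy and Senger showed that mod $(p^c,v_1^{p^n})$ syntomic cohomology factors through $R\mapsto R/p^{c(n+2)}$. We prove that the exponent $n+c+1$ suffices and that no smaller exponent does. More generally, over the ring of integers $\cO_K$ of any $p$-adic field, we find all $b\in\cO_K$ such that $R/b$ determines the mod $p^c$ syntomic cohomology of $R$, either in a given weight or modulo a given Bott class. We also find the optimal exponent for the prismatization. As an application we compute every even algebraic $K$-group of $\cO_K/b$, extending the Dennis--Stein formula for $\K_2$.
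\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One expects a $p$-adic cohomology theory with finite coefficients to see a ring only to finite $p$-adic precision. Hahn, Levy and Senger \cite{HLS} established a strong form of this, which they call \emph{crystallinity}: for $n\geq c-1$, the functor $R\mapsto \Z/p^c(*)(R)/v_1^{p^n}$ on animated rings factors through $R\mapsto R/p^{c(n+2)}$. For $c=1$ the exponent is optimal, by Krause and Senger \cite{KS}. The optimal exponents in general, and the situation over a ramified base, are posed as questions in \cite[\S1.6]{HLS}.

In this paper we do three things.
\begin{enumerate}
\item We find the exact precision seen by syntomic cohomology, over any $p$-adic ring of integers. One form of the result treats a single weight. It involves no quotient by $v_1$ and no condition like $n\geq c-1$.
\item We find the exact precision seen by the prismatization modulo $(p^c,v_1^k)$.
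\item We compute the even $K$-groups of all quotients of $p$-adic rings of integers.
\end{enumerate}

Throughout, $K/\Q_p$ is a finite extension with ring of integers $\cO=\cO_K$, uniformizer $\pi$, ramification index $e$ and residue field $\kappa$. The valuation $\nu$ is normalized by $\nu(p)=1$. We fix an integer $c\geq 1$ and a nonzero element $b\in\pi\cO$. For an animated $\cO$-algebra $R$, the quotient $R/b$ is derived, and $\Z/p^c(j)(R)$ is the syntomic cohomology of its $p$-completion. A functor on animated $\cO$-algebras \emph{factors through reduction mod $b$} if it is equivalent to $R\mapsto \Psi(R/b)$ for some functor $\Psi$ on animated $\cO/b$-algebras.

\subsection{Sharp crystallinity for syntomic cohomology}

The answer is expressed by the function
\[
\gamma(j)=\min_{\alpha\in\Z_{\geq 0}}\left(\alpha+\frac{j}{(p-1)p^{\alpha}}\right),\qquad j>0 .
\]
A \emph{Bott class of weight $w\geq 1$} is an element $\beta\in H^0(\Z/p^c(w)(\cO))$ of order $p^c$. Any lift of $v_1^k$ modulo $p^c$ is a Bott class of weight $(p-1)k$. If $\zeta_{p^c}\in K$, so is any power of the usual Bott element, in the corresponding weight.

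\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}
\item For $j\geq 1$, the functor $R\mapsto \Z/p^c(j)(R)$ factors through reduction mod $b$ if and only if
\[\nu(b)>c+\gamma(j).\]
\item For a Bott class $\beta$ of weight $w$, the functor $R\mapsto\Z/p^c(*)(R)/\beta$ factors through reduction mod $b$ if and only if
\[\nu(b)\geq c+\gamma(w).\]
\end{enumerate}
When the inequality fails, even the set-valued functor $H^1$ does not factor.
\end{thm}

For an integer $l\geq 1$, we have $\gamma(j)\leq l$ exactly when $j\leq (p-1)p^{l-1}$, and similarly for strict inequalities. The case $K=\Q_p$ therefore reads as follows.

\begin{cor}\label{cor:Zp}
On animated rings:
\begin{enumerate}
\item for $j\geq 1$, the functor $\Z/p^c(j)$ factors through $R\mapsto R/p^m$ if and only if $j<(p-1)p^{m-c-1}$;
\item for $k\geq 1$ divisible by $p^{c-1}$, the functor $\Z/p^c(*)/v_1^k$ factors through $R\mapsto R/p^m$ if and only if $k\leq p^{m-c-1}$.
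\end{enumerate}
In particular, the optimal exponent modulo $(p^c,v_1^{p^n})$ is $n+c+1$.
\end{cor}

\begin{rmk}
Theorem \ref{thm:main} settles two further questions of \cite[\S1.6]{HLS}. Over $\Z_p[\zeta_p]$, with $\beta$ the Bott element, mod $(p,\beta^k)$ syntomic cohomology factors through reduction mod $(\zeta_p-1)^m$ exactly when $m\geq(p-1)(1+\gamma(k))$. And since $\gamma(p-1)=1$, mod $(p,v_1)$ syntomic cohomology requires $p^2\mid b$ over every $K$. So $p^2$ cannot be replaced by $p\pi$ for any ramified $K$.
\end{rmk}

Part (2) comes from a statement about stacks. Here $X$ ranges over derived $p$-adic formal $\cO$-schemes, and vanishing loci are derived.

\begin{thm}\label{thm:stack}
For a Bott class $\beta$ of weight $w$, the functor $X\mapsto (X^{\Syn})_{p^c=\beta=0}$ factors through $X\mapsto X_{b=0}$ if and only if $\nu(b)\geq c+\gamma(w)$. In that case so do the corresponding loci in $X^{\Nyg}$ and $X^{\prism}$.
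\end{thm}

The prismatization on its own needs less, and the gain grows with $c$. Let $I$ be the Hodge--Tate ideal. When $p^{c-1}\mid k$, the equations $I^k=0$ and $v_1^k=0$ agree modulo $p^c$, so the following answers the question singled out as an example in \cite[\S1.6]{HLS}.

\begin{thm}\label{thm:prism}
Let $K=\Q_p$, let $k,m\geq 1$, and put $c'=\max(c,2)$. The functor $X\mapsto(X^{\prism})_{p^c=I^k=0}$ factors through $X\mapsto X_{p^m=0}$ if and only if
\[m\geq c'\quad\text{and}\quad k\leq (c'-1)\,p^{m-c'+1}.\]
\end{thm}

For instance, if $c\geq 2$ and $n\geq c-2$, the optimal exponent modulo $(p^c,v_1^{p^{n+1}})$ is $n+c-\lfloor\log_p(c-1)\rfloor$, where \cite{HLS} has $c(n+2)$.

\subsection{Applications to \'etale cohomology and $K$-theory}

Write $C=\mathbb{C}_p$. The first application extends the results of \cite[\S1.2]{HLS} on \'etale cohomology complexes to ramified $K$, with a bound that is linear rather than quadratic in $c$.

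\begin{cor}\label{cor:etale}
Let $j\geq 1$ and $\nu(b)>c+\gamma(j)$. For a smooth qcqs $p$-adic formal $\cO$-scheme $X$, the complex $\tau^{\leq j}R\Gamma_{\et}(X_C,\Z/p^c)$ with its Galois action is a functor of $X_{b=0}$.
\end{cor}

The second application uses both directions of the main theorem.

\begin{thm}\label{thm:K}
Let $i\geq 1$, and let $p^r$ be the order of $H^0(K,\Q_p/\Z_p(i))$. The map $\K_{2i}(\cO;\Z_p)\to \K_{2i}(\cO/b)$ is surjective, and
\[
\K_{2i}(\cO/b)\cong\Z/p^t,\qquad t=\max\bigl(0,\ \min\bigl(r,\ \lfloor \nu(b)-\gamma(i)\rfloor\bigr)\bigr).
\]
\end{thm}

For $\Z/p^m$ and $i=(p-1)k$, the floor equals $m-1-\lceil\log_p k\rceil$. Combined with \cite[Proposition 1.5]{AKN}, the theorem also gives the order of every odd $K$-group of $\cO/b$.

\subsection{Comparison with earlier work}

For $i=1$, Theorem \ref{thm:K} is the formula of Dennis and Stein \cite{DS}. Antieau, Krause and Nikolaus \cite{AKN} gave an algorithm for $\K_*(\cO/b)$ and proved that the even groups eventually vanish. For $\Z/p^m$, surjectivity is proved in \cite{HLS}, and \cite{KS} decides which even groups vanish. We know of no earlier formula for the orders in general, nor of a proof of cyclicity for general $K$.

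Several ideas below are borrowed. From \cite{HLS} we take the reduction of crystallinity to the vanishing of $b$ in a ring stack. Lemma \ref{lem:witt}(1) is the rigidity argument of Drinfeld in \cite{Katz}, and it contains the identity $V(p^{c-1})=p^c$ of Devalapurkar (see \cite[\S6.3]{Petrov}) used in \cite{HLS}. Our lower bound is modelled on the mod $p$ argument of \cite{KS}, which follows a class through iterated divided Frobenii using generators of prismatic envelopes from \cite{AKN}. Expressions of the shape $c+\gamma(j)$ are familiar from the ramification bounds of Fontaine \cite{Fontaine} and Caruso--Liu \cite{CL}.

The main new ingredients are the affine blowup of \S\ref{sec:weight}, which trivializes $b$ without changing syntomic cohomology in low weights, and the integral classes of \S\ref{sec:sharp}. Our proofs do not use the crystallinity theorems of \cite{HLS}.

\subsection{Questions}

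We leave two variants open. We also do not address the results of \cite{HLS} on ring spectra, or part (4) of their Theorem 1.1.

\begin{qst}
What is the optimal bound for $X^{\Nyg}$ on its own? Theorem \ref{thm:stack} gives only a sufficient condition.
\end{qst}

\begin{qst}
Is the bound of Theorem \ref{thm:prism} still necessary if one remembers only the prismatic cohomology complex, and not the stack?
\end{qst}

\subsection{Outline}

Section \ref{sec:prism} proves Theorem \ref{thm:prism}. Section \ref{sec:syn} constructs the factorizations of Theorems \ref{thm:main} and \ref{thm:stack}, and Section \ref{sec:sharp} shows that they are optimal. Theorem \ref{thm:K} is proved in Section \ref{sec:K}.

\section{Crystallinity for prismatization}\label{sec:prism}

\subsection{Background on ring stacks}

We use the stacks of \cite{Drinfeld,BL1,BL2,Bhatt}; see \cite[\S\S2--3]{HLS} for a summary.

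\begin{rec}\label{rec:stacks}
A point of $\Z_p^{\prism}$ with values in a $p$-nilpotent ring $T$ is a Cartier--Witt divisor $\iota\colon I\to W(T)$. Locally $I$ is free, and a generator maps to $[x]+V(v)$ with $x$ nilpotent and $v$ a unit. The Hodge--Tate ideal is generated by $x$. A point of $\Z_p^{\Nyg}$ is a filtered Cartier--Witt divisor $\iota\colon M\to W$, in which $M$ is an affine $W$-module scheme.

Write $\G$ for either of the ring stacks $W/I$ and $W/M$. The stacks $X^{\prism}$ and $X^{\Nyg}$ classify $\G$-valued points of $X$. There are maps $j_{HT},j_{dR}\colon X^{\prism}\to X^{\Nyg}$, with coequalizer $X^{\Syn}$. The identification of $W/M$ with $W/I$ is induced by the identity of $W$ along $j_{HT}$, and by $F\colon W\to W$ along $j_{dR}$. All three constructions preserve derived fiber products.
\end{rec}

Let $?$ stand for $\prism$, $\Nyg$ or $\Syn$, and let $Y\to\cO^{?}$ be a stack. Then $\G(Y)$ is an animated $\cO$-algebra. A \emph{trivialization of $b$ over $Y$} is a path from $b$ to $0$ in $\G(Y)$, or equivalently a lift of $Y$ to $(\cO/b)^{?}$. If $Y$ is classical, the trivializations form a set. For $?=\prism,\Nyg$, any two differ by a section of the affine group scheme $\ker\iota$.

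The following formal lemma is implicit in \cite{HLS,KS}.

\begin{lem}\label{lem:formal}
\leavevmode
\begin{enumerate}
\item If a functor $\Phi$ factors through reduction mod $b$, then $\Phi(R)\to\Phi(R/b)$ is a split monomorphism for every $R$.
\item The functor $X\mapsto X^{?}\times_{\cO^{?}}Y$ factors through $X\mapsto X_{b=0}$ if and only if $b$ has a trivialization over $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
The reduction mod $b$ of $R\to R/b$ is $R/b\to R/b\otimes_{\cO}\cO/b$. Multiplication is a retraction of this map, which gives (1). Given a trivialization,
\begin{equation}\label{eq:factor}
X^{?}\times_{\cO^{?}}Y\simeq (X_{b=0})^{?}\times_{(\cO/b)^{?}}Y .
\end{equation}
Conversely, given a factorization, (1) with $R=\cO$ provides a section of $(\cO/b)^{?}\times_{\cO^{?}}Y\to Y$.
\end{proof}

\begin{lem}\label{lem:witt}
Let $T$ be a ring.
\begin{enumerate}
\item If $p^cT=0$, then $p^{c-1}$ kills the kernel of $W(T)\to W(T/pT)$. Moreover $V^N(p^{c-1})=p^{N+c-1}$ in $W(T)$ for all $N\geq0$.
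\item Suppose $pT=0$. Let $\xi=[x]+V(v)$ with $x^p=0$ and $v$ a unit. If $z\in W(T)$ satisfies $\xi z=0$, then $Fz=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Witt vectors with coordinates in a square-zero ideal add coordinatewise. So $p$ kills the kernel of $W(T/p^{i+1}T)\to W(T/p^iT)$ for $i\geq1$, which gives the first claim. Applying it to $p-V(1)$ gives $V(p^{c-1})=p^c$, and we iterate.

(2) Since $x^p=0$, we have $\xi z=[xz_0]+V(v\,Fz)$, where $z_0$ is the first coordinate of $z$. Both summands must vanish.
\end{proof}

\subsection{The optimal exponent}

\begin{proof}[Proof of Theorem \ref{thm:prism}]
Let $Z=(\Z_p^{\prism})_{p^c=I^k=0}$. This stack is classical, since $p$ and $I$ form a regular sequence on a flat cover. By Lemma \ref{lem:formal}, we must decide when there is a section $\sigma$ of $I$, natural in $\Spec T\to Z$, with $\iota(\sigma)=p^m$.

\emph{Sufficiency.} Since $Z$ grows with $c$, we may assume $c\geq2$. Put $N=m-c+1\geq 1$. Choose locally a generator $s$ of $I$, write $\iota(s)=[x]+V(v)$, and set
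\[
U=[x^{p^N}],\qquad u=F^{N-1}(v),\qquad D=F^N(\iota(s))=U+pu .
\]
The bound on $k$ gives $U^{c-1}=0$. The expression
\[
g(U,u)=\sum_{i=0}^{c-2}p^{c-2-i}(-U)^iu^{-i-1}
\quad\text{satisfies}\quad
(U+pu)\,g(U,u)=p^{c-1}-(-U/u)^{c-1}.
\]
So $\sigma=V^N(g(U,u))\,s$ has $\iota(\sigma)=V^N(p^{c-1})=p^m$, by Lemma \ref{lem:witt}(1).

We check that $\sigma$ is independent of $s$. Replacing $s$ by $[a]s$ multiplies $U$ and $u$ by $F^N[a]$. Since $g$ is homogeneous of degree $-1$, this does not change $\sigma$. Replacing $s$ by $(1+Va)s$ fixes $U$ and replaces $u$ by $u'=u+a'D$, where $a'=F^{N-1}a$. As $F^N(1+Va)=1+pa'$, we need the vanishing of
\[\Delta=(1+pa')\,g(U,u')-g(U,u).\]
Work in the domain $\Z[U,u^{\pm1},a',u'^{-1}]$. There $U+pu'=(1+pa')D$, so
\[D\Delta=(-U)^{c-1}(u^{1-c}-u'^{\,1-c}).\]
The last factor is divisible by $u'-u=a'D$. Hence $\Delta$ is divisible by $U^{c-1}$, and it vanishes in $W(T)$. The local sections therefore glue to a natural one.

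\emph{Necessity for $c\geq2$.} The divisor $V(1)$ over $\Z/p^c$ shows that $m\geq c$. Put $N=m-c+1$, and suppose $k>(c-1)p^N$. Then $h=\min(c,k/p^N)>c-1\geq1$. Let $J\subset\cO_C$ be the ideal of elements of valuation at least $h$, and let $x^{p^N}=p$. The divisor $[x]-V(1)$ over $\cO_C/J$ is a point of $Z$. So $p^m$ lies in $([x]-V(1))W(\cO_C)+W(J)$. The $N$th ghost component kills $[x]-V(1)$. Since $h\geq1$, it sends $W(J)$ to elements of valuation at least $N+h$. Thus $m\geq N+h>m$, a contradiction.

\emph{Necessity for $c=1$.} Consider the divisor $[x]-V(1)$ over $\F_p[x]/x^k$. In Witt coordinates, the equation $([x]-V(1))\sigma=p^m$ gives
\[
x\sigma_0=0,\qquad x^{p^i}\sigma_i=\sigma_{i-1}^p\quad(0<i<m),\qquad x^{p^m}\sigma_m=\sigma_{m-1}^p+1 .
\]
So $\sigma_{m-1}$ is a unit. Suppose $k>p^{m-1}$. By induction on $l=1,\dots,m$, the element $x^{p^{m-l}}\sigma_{m-l}$ has $x$-adic order $lp^{m-l}\leq p^{m-1}<k$. For $l=m$ this contradicts $x\sigma_0=0$.

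Finally suppose $m=1$. The same equations show that, for the divisor $-V(1)$ over $\F_p[\epsilon]/\epsilon^p$, the element $\sigma$ is a unit. It is then not fixed by the automorphism $[1+\epsilon]$ of this divisor, contradicting naturality.
\end{proof}

\section{Crystallinity for syntomification}\label{sec:syn}

\subsection{Background on quasiregular semiperfectoid rings}

Put
\[
A=W(\cO_C^\flat),\qquad q=[(\zeta_p,\zeta_{p^2},\dots)],\qquad \mu=q-1,\qquad d=\varphi(\mu)/\mu .
\]
Then $(A,(d))$ is the prism of $\cO_C$, and $[y]\equiv y^\sharp$ modulo $d$. A bar denotes reduction mod $p$. We extend $\nu$ to $C^\flat$ by $\nu(y)=\nu(y^\sharp)$, so that $\nu(\bar d)=1$ and $\nu(\bar\mu)=1/(p-1)$.

A \emph{test ring} is a $p$-torsionfree quasiregular semiperfectoid (qrsp) $\cO$-algebra $S$ which admits an $\cO$-algebra map $\cO_C\to S$. We call such a map a \emph{chart}; it is not part of the data. The terms of the $p$-completed \v Cech nerve $S^\bullet$ of $\cO\to\cO_C$ are test rings.

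\begin{rec}\label{rec:qrsp}
Let $S$ be a qrsp ring with prism $(\prism_S,I)$. Put $N^i\prism_S=\varphi^{-1}(I^i\prism_S)$ for $i\geq 0$, and $N^i\prism_S=\prism_S$ for $i<0$. Let $\cR_S=\bigoplus_{i\in\Z}N^i\prism_S$.
\begin{enumerate}
\item We have $S^{\prism}=\Spf\prism_S$ and $S^{\Nyg}=\Spf(\cR_S)/\G_m$. The maps $j_{dR}$ and $j_{HT}$ are induced by $\can\colon\cR_S\to\bigoplus_i\prism_S$ and $\varphi\colon\cR_S\to\bigoplus_iI^i$. Quasisyntomic covers induce flat covers of these stacks, and $R\Gamma(R^{\Syn},\cO\{j\})=\Z_p(j)(R)$ for quasisyntomic $R$. See \cite[\S5.5]{Bhatt} and \cite[\S6]{GM}.
\item Over $\cO_C^{\prism}$, the map $\cO_C\to W/I$ lifts to the map $A\to W$ given by the $\delta$-structure. Over $\cO_C^{\Nyg}$, the map $\cO_C\to W/M$ lifts to the same map precomposed with $\varphi^{-1}$ \cite[\S5.5]{Bhatt}. These lifts preserve Teichm\"uller elements, which we denote by the same symbols.
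\item If $S$ is an algebra over $\Z_p[\zeta_{p^\infty}]$, the Breuil--Kisin twists can be trivialized so that
\[\Z_p(j)(S)=\fib\bigl(\varphi/d^j-1\colon N^j\prism_S\to\prism_S\bigr),\]
with $\mu$ representing the class of the chosen roots of unity \cite[\S2.6]{BL1}. A Bott class of weight $w$ becomes a unit multiple of $\mu^w$ modulo $p^c$.
\item Suppose $S$ is $p$-torsionfree and is an algebra over $\cO_C$, or over the ring of integers of another perfectoid subfield containing $\zeta_{p^\infty}$. Then $\varphi/d^i$ identifies $N^i/N^{i+1}$ with the $i$th stage of the conjugate filtration on $\prism_S/d$ \cite[Theorem 12.2]{BS}. That filtration has $p$-torsionfree graded pieces \cite[Lemma 4.25]{BMS}. It follows that $\prism_S$, $\prism_S/d^i$ and $\prism_S/N^i$ are $p$-torsionfree, that $d$ is a nonzerodivisor on $\prism_S/p$, and that
\[N^i\prism_S/p=\{x\in\prism_S/p : x^p\in (d^i)\}\qquad(i\geq0).\]
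\end{enumerate}
We also use that $\Z/p^c(j)$ preserves sifted colimits of animated rings \cite[\S7.4]{BL1}.
\end{rec}

\subsection{Trivializing $b$}

Given a chart of $S$ and a rational number $w>0$, let $\fa_w=(p,[\varpi])\subset\prism_S$, where $\varpi\in\cO_C^\flat$ has valuation $w/(p-1)$. For integral $w$ this is $(p,\mu^w)$.

\begin{dfn}\label{dfn:trunc}
A \emph{truncation of depth $w$} assigns, functorially in test rings $S$, a $\prism_S/p^c$-algebra $B$ and a graded $\cR_S/p^c$-algebra $B_*$, together with graded ring maps
\[\can\colon B_*\to\textstyle\bigoplus_iB,\qquad \varphi\colon B_*\to\bigoplus_iI^i\otimes B\]
compatible with those of $\cR_S$. We require that
\begin{enumerate}
\item[(a)] $\can$ identifies $B_0$ with $B$, and $\fa_wB\subset pB$ for every chart;
\item[(b)] $\can$ and $\varphi$ are jointly injective.
\end{enumerate}
Let $Y_S\to S^{\Syn}$ be the coequalizer of the resulting maps $\Spec B\rightrightarrows\Spec(B_*)/\G_m$.
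\end{dfn}

\begin{prop}\label{prop:triv}
Given a truncation of depth $w$ with $\nu(b)\geq c+\gamma(w)$, the element $b$ has a trivialization over $Y_S$ which is natural in $S$.
\end{prop}

\begin{proof}
Let $\alpha$ attain the minimum defining $\gamma(w)$. Comparing with $\alpha+1$ gives $w\leq p^{\alpha+1}$. Write $b=p^{c+\alpha}y$, so that $y\in\cO$ and $p^\alpha\nu(y)\geq w/(p-1)$. Choose $y^\flat\in\cO_C^\flat$ with $(y^\flat)^\sharp=y$. By (a), for every chart,
\begin{equation}\label{eq:vanish}
d^{p^{\alpha+1}}=0\quad\text{and}\quad (y^\flat)^{p^\alpha}=0\qquad\text{in }B/pB .
\end{equation}

We first work over $\Spec B$. A \emph{good lift} is an element $\tilde y\in W(B)$ with $F^\alpha\tilde y=0$ in $W(B/pB)$, together with a path from $y$ to $\tilde y$ in $\G(B)$. Each chart gives a good lift $[y^\flat]$. In characteristic $p$ we have $p^\alpha=V^\alpha F^\alpha$, so Lemma \ref{lem:witt}(1) gives $p^{c+\alpha}\tilde y=0$ in $W(B)$. Multiplying the path by $p^{c+\alpha}$ therefore gives a trivialization of $b$.

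This trivialization does not depend on the good lift. Indeed, fix a chart, and let $\xi\in W(B)$ be the image of $d$. Two good lifts differ by an element $z\in W(B)$ with $\xi z=\tilde y_1-\tilde y_2$, and the two trivializations differ by $p^{c+\alpha}z$. In $W(B/pB)$ we have $F^\alpha(\xi)F^\alpha(z)=0$. By \eqref{eq:vanish}, Lemma \ref{lem:witt}(2) applies to $F^\alpha(\xi)$, and gives $F^{\alpha+1}z=0$. So $p^{\alpha+1}z=0$ in $W(B/pB)$, and $p^{c+\alpha}z=0$ in $W(B)$. We obtain a canonical trivialization $\sigma$ over $\Spec B$.

Now work over $\Spec(B_*)/\G_m$. Fix a chart. By Recollection \ref{rec:qrsp}(2), there is a path from $y$ to $[(y^\flat)^{1/p}]\in W(B_0)$. In $W(B_0/pB_0)$,
\[p^{\alpha+1}[(y^\flat)^{1/p}]=V^{\alpha+1}[(y^\flat)^{p^\alpha}]=0 .\]
So $p^{c+\alpha}$ kills this lift, and we get a trivialization $\sigma'$ of $b$. Along $j_{dR}$ the lift is transformed by $F$, and along $j_{HT}$ it is transformed by $\varphi\colon B_0\to B$. In both cases it becomes a good lift with underlying element $[y^\flat]$. Hence $j_{dR}^*\sigma'=\sigma=j_{HT}^*\sigma'$, and $\sigma'$ descends to $Y_S$.

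By (b), a section of the affine scheme $\ker\iota$ is determined by its pullbacks along $j_{dR}$ and $j_{HT}$. So $\sigma'$ is the only trivialization with both pullbacks equal to $\sigma$. It is therefore independent of the chart and natural in $S$.
\end{proof}

Since the spaces of trivializations are discrete, Proposition \ref{prop:triv} gives a trivialization of $b$ over
\[Y=\operatorname*{colim}_{\Delta^{\mathrm{op}}}Y_{S^\bullet}\longrightarrow\cO^{\Syn}.\]

\subsection{Reduction modulo a Bott class}

\begin{proof}[Proof of sufficiency in Theorems \ref{thm:stack} and \ref{thm:main}(2)]
Take $B=\prism_S/(p^c,\beta)$ and $B_*=\cR_S/(p^c,\beta)$, with $\beta$ in degree $w$. In a chart we may replace $\beta$ by $\mu^w$. This is a nonzerodivisor on $\prism_S/p$ and $\cR_S/p$. So both quotients agree with the derived ones and are flat over $\Z/p^c$.

Condition (a) of Definition \ref{dfn:trunc} is clear. By flatness, it suffices to check (b) for $c=1$. Suppose that $x\in N^i\prism_S/p$ is killed by $\can$ and $\varphi$. This means that
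\[x=\mu^wx',\qquad \varphi(x)=d^i\mu^wx'',\qquad\text{for some } x',x''\in\prism_S/p.\]
If $i>w$, then $\varphi(x')=d^{i-w}x''$, so $x'\in N^{i-w}\prism_S/p$ by Recollection \ref{rec:qrsp}(4). For $i\leq w$ the last conclusion is trivial. In either case $x$ vanishes in $B_i$.

We thus have a truncation of depth $w$, and $Y=(\cO^{\Syn})_{p^c=\beta=0}$ by flat descent. Lemma \ref{lem:formal}(2) gives the factorizations of Theorem \ref{thm:stack}.

For a polynomial $\cO/b$-algebra $\bar P$, put
\begin{equation}\label{eq:Psi}
\Psi_j(\bar P)=R\Gamma\bigl(\bar P^{\Syn}\times_{(\cO/b)^{\Syn}}Y,\ \cO\{j\}\bigr).
\end{equation}
Extend $\Psi_j$ to animated $\cO/b$-algebras by left Kan extension. By \eqref{eq:factor}, the functors $\Psi_j(R/b)$ and $\Z/p^c(j)(R)/\beta$ agree on polynomial $\cO$-algebras. Both preserve sifted colimits, so they agree in general.
\end{proof}

\subsection{A single weight}\label{sec:weight}

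Now fix $j\geq 1$ with $\nu(b)>c+\gamma(j)$. We will make an ideal $\fa_w$ divisible by $p$, rather than killing it. If $w>j$, this is invisible in weight $j$.

Let $s$ be the least integer greater than $ej/(p-1)$, and put $w=(p-1)s/e>j$. If $\alpha$ attains the minimum defining $\gamma(j)$, then $ep^\alpha(\nu(b)-c-\alpha)$ is an integer greater than $ej/(p-1)$. It is therefore at least $s$, and so $\nu(b)\geq c+\gamma(w)$.

\begin{cnstr}\label{cnstr:blowup}
The kernel $\mathfrak n$ of $\prism_S\to(\prism_S/I)/\pi$ is $(d,[\pi^\flat])=(p,[\pi^\flat])$ in any chart. So $\fa_w=(p)+\mathfrak n^s$ does not depend on the chart. Define
\[
\cD_S=\prism_S[\fa_w/p]\subset\prism_S[1/p].
\]
In a chart, $\fa_w=(p,\mu^j[\tau])$, where $\tau\in\cO_C^\flat$ has valuation $(w-j)/(p-1)>0$. Thus $\cD_S$ is generated over $\prism_S$ by $t=\mu^j[\tau]/p$, and
\begin{equation}\label{eq:phit}
\varphi(t)=d^j[\tau]^{p-1}t .
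\end{equation}
In particular $\varphi$ preserves $\cD_S$. Put $N^i\cD_S=\{x\in\cD_S:\varphi(x)\in I^i\cD_S\}$, which is all of $\cD_S$ for $i\leq 0$. Finally set $B=\cD_S/p^c$ and $B_i=N^i\cD_S/p^c$.

This is a truncation of depth $w$. Condition (a) is clear. For (b), let $x\in N^i\cD_S$ satisfy $x=p^cx'$ and $\varphi(x)\in p^cI^i\cD_S$. Then $x'\in N^i\cD_S$, since $\cD_S$ is $p$-torsionfree.
\end{cnstr}

\begin{lem}\label{lem:quot}
\leavevmode
\begin{enumerate}
\item For $i\leq j$, the map $N^i\cD_S/N^i\prism_S\to\cD_S/\prism_S$ is bijective.
\item In a chart, $\varphi/d^j-1\colon N^j\cD_S/N^j\prism_S\to\cD_S/\prism_S$ is bijective.
\item For a map $S\to S'$ of test rings, $(\cD_S/\prism_S)\otimes^L_{\prism_S}\prism_{S'}\simeq\cD_{S'}/\prism_{S'}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\cD_S=\prism_S+t\cD_S$, and $t\cD_S\subset N^j\cD_S$ by \eqref{eq:phit}. This gives surjectivity in (1). Injectivity holds because $\prism_S/d^i$ is $p$-torsionfree.

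Give $\cD_S/\prism_S$ the exhaustive increasing filtration by degree in $t$. Since $\mu^j[\tau]$ is a nonzerodivisor mod $p$, the graded pieces are $(\prism_S/p)\,t^r$ for $r\geq1$. This proves (3). Under the bijection (1), the map $\varphi/d^j$ preserves the filtration. On the $r$th graded piece it is
\[x\longmapsto d^{j(r-1)}\tau^{(p-1)r}x^p .\]
Since $\prism_S/p$ is $\tau$-adically complete, this map minus the identity is inverted by a geometric series. This proves (2).
\end{proof}

\begin{prop}\label{prop:invisible}
For a map $S\to S'$ of test rings, the natural map
\[\Z/p^c(j)(S')\longrightarrow R\Gamma\bigl(S'^{\,\Syn}\times_{S^{\Syn}}Y_S,\ \cO\{j\}\bigr)\]
is an equivalence.
\end{prop}

\begin{proof}
Fix a chart of $S$. Let $Q=\bigoplus_iN^i\cD_S/N^i\prism_S$, a graded $\cR_S$-module, and let $Q'=Q\otimes^L_{\cR_S}\cR_{S'}$. By Recollection \ref{rec:qrsp}(1), the cofiber of our map is the mod $p^c$ reduction of the fiber of
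\begin{equation}\label{eq:cofiber}
\varphi/d^j-\can\colon Q'_j\longrightarrow(\cD_S/\prism_S)\otimes^L_{\prism_S}\prism_{S'} .
\end{equation}
Let $a\in\cR_S$ be the element $1$ in degree $-1$. By Lemma \ref{lem:quot}(1), the derived quotient $Q/a$ lives in degrees $\geq j$. The rings $\cR_S/a$ and $\cR_{S'}/a$ live in degrees $\geq 0$, so $Q'/a$ also lives in degrees $\geq j$. Hence inverting $a$ does not change $Q'_j$. In other words, the map $\can$ in \eqref{eq:cofiber} is an equivalence.

By Lemma \ref{lem:quot}(1) and (3), the natural maps now identify \eqref{eq:cofiber} with the map of Lemma \ref{lem:quot}(2) for $S'$. That map is bijective.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:main}(1)]
Use the stack $Y$ associated with Construction \ref{cnstr:blowup}, and define $\Psi_j$ by \eqref{eq:Psi}. As before, it suffices to show that the natural map
\[\Z/p^c(j)(P)\longrightarrow R\Gamma\bigl(P^{\Syn}\times_{\cO^{\Syn}}Y,\ \cO\{j\}\bigr)\]
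is an equivalence for $P=\cO[X_1,\dots,X_n]$. Let $P^\bullet$ be the \v Cech nerve of $P\to\cO[X_1^{1/p^\infty},\dots,X_n^{1/p^\infty}]$. Each $P^l\widehat\otimes_{\cO}S^r$ is a test ring. By descent, our map is the limit over $l$ and $r$ of the maps of Proposition \ref{prop:invisible} for $S^r\to P^l\widehat\otimes_{\cO}S^r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:etale}]
By Zariski descent, $\Z/p^c(j)(X_{\cO_C})$ is a functor of the $\cO/b$-scheme $(X_{\cO_C})_{b=0}$. The Galois group acts on this scheme through $\cO_C/b$. By \cite[Theorem 10.1]{BMS}, the comparison map to $R\Gamma_{\et}(X_C,\Z/p^c(j))$ is an equivalence after applying $\tau^{\leq j}$. It remains to untwist.
\end{proof}

\section{Optimality}\label{sec:sharp}

By Lemma \ref{lem:formal}(1), we can obstruct a factorization by finding a class which dies modulo $b$. Let $L$ be the completion of $K(\zeta_{p^\infty})$. This is a perfectoid field with finite residue field $\kappa_L$, and $L^\flat$ is the completed perfection of a field $\kappa_L((\varpi))$. The elements $\mu$ and $d$ lie in $A_L=W(\cO_L^\flat)$. Choose $b^\flat\in\cO_L^\flat$ with $\nu(b^\flat)=\nu(b)$.

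Fix $j\geq1$. By Recollection \ref{rec:qrsp}(3), every $z\in A_L$ defines a class in $H^1(\Z/p^c(j)(\cO_L))$. Its \'etale realization is the character
\[
z/\mu^j\in W_c(L^\flat)/(\varphi-1)=\Hom\bigl(\Gal(\bar L/L),\Z/p^c\bigr),
\]
where we trivialize Tate twists by the chosen roots of unity.

\subsection{Classes that die modulo $b$}

Put $d_i=\varphi^i(d)$ for $i\in\Z$, so that $\varphi^{i+1}(\mu)=d_i\varphi^i(\mu)$. For $i\geq-1$ put
\[
D_i=\prod_{l=0}^{i}d_{i-l}^{\,p^l},\qquad\text{so that}\qquad D_{i+1}=d_{i+1}D_i^p=d^{p^{i+1}}\varphi(D_i).
\]

\begin{lem}\label{lem:f}
There are elements $f_i\in\prism_{\cO_L/b}$ for $i\geq-1$, with $f_{-1}=[b^\flat]^{1/p}$ and $\varphi(f_i)=d^{p^{i+1}}f_{i+1}$.
\end{lem}

\begin{proof}
The $p$-torsionfree qrsp ring $S=\cO_L\langle X^{1/p^\infty}\rangle/(X)$ maps to $\cO_L/b$ with $X^\flat\mapsto b^\flat$. By Recollection \ref{rec:qrsp}(4), $p$ and all $d_i$ are nonzerodivisors in $\prism_S$. So it suffices to show that the fractions $f_i=[X^\flat]^{p^i}/D_i$ lie in $\prism_S$. This is clear for $i=-1$, and it holds for $i=0$ because $X=0$ in $S$. For $i\geq0$,
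\[p\,\delta(f_i)=\varphi(f_i)-f_i^p=(d^{p^{i+1}}-d_{i+1})f_{i+1}.\]
The element $(d^{p^{i+1}}-d_{i+1})/p$ of $A_L$ is a unit, as one sees by setting $q=1$. So $f_{i+1}$ is a unit multiple of $\delta(f_i)$, and we conclude by induction.
\end{proof}

For any $n\geq 1$ with $p^{n+1}\geq j$, define
\[
G=\varphi^{-n}(\mu)^j\prod_{l=0}^nd_{-l}^{\,\min(j,p^l)}\in A_L .
\]
This does not depend on $n$, because $\varphi^{-n}(\mu)=d_{-n-1}\varphi^{-n-1}(\mu)$. Since $\nu(\bar d_{-l})=p^{-l}$,
\begin{equation}\label{eq:valG}
\nu(\bar G)=\sum_{l\geq0}\min(1,j/p^l)=1+\gamma(j).
\end{equation}
The second equality holds because the summands equal to $1$ form an initial segment containing $l=0$, and $\sum_{l>\alpha}j/p^l=j/((p-1)p^\alpha)$.

\begin{lem}\label{lem:die}
For every $\eta\in A_L$, the kernel of
\begin{equation}\label{eq:reduce}
H^1(\Z/p^c(j)(\cO_L))\longrightarrow H^1(\Z/p^c(j)(\cO_L/b))
\end{equation}
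contains a class with character $\eta[b^\flat]/G$.
\end{lem}

\begin{proof}
For $i\geq-1$ put $u_i=\mu^jD_i/\varphi^i(G)$. Taking $n\geq i$ in the definition of $G$, we find
\[
u_i=\prod_{l=0}^{i}d_{i-l}^{\,p^l-\min(j,p^l)}\prod_{l=i+1}^{n}d_{i-l}^{\,j-\min(j,p^l)} .
\]
So $u_i\in A_L$, and $d^{p^i-j}$ divides $u_i$ for large $i$. Also $d^{p^{i+1}}\varphi(u_i)=d^ju_{i+1}$. Hence the elements
\[z_i=\varphi^i(\eta)\,u_if_i\in\prism_{\cO_L/b}\]
tend to zero $d$-adically and satisfy $\varphi(z_i)=d^jz_{i+1}$. Their sum $z=\sum_{i\geq-1}z_i$ satisfies $\varphi(z)=d^j(z-z_{-1})$. So $z\in N^j\prism_{\cO_L/b}$ and $(\varphi/d^j-1)z=-z_{-1}$.

Now $z_{-1}$ is the image of the element $\mu^j\varphi^{-1}(\eta[b^\flat]/G)$ of $A_L$. The class of that element is thus killed by \eqref{eq:reduce}, and it has the stated character.
\end{proof}

\begin{prop}\label{prop:kernel}
If $\nu(b)\leq c+\gamma(j)$, the kernel of \eqref{eq:reduce} contains a class with nonzero character. If $\nu(b)<c+\gamma(j)$, it contains a class with ramified character.
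\end{prop}

\begin{proof}
Write $d=[\bar d]+p\epsilon$, where $\epsilon\in A_L$ is a unit. The element $G/d$ is a product of factors $h=[\bar h]+pa_h$ with $a_h\in A_L$ and $\nu(\bar h)\leq1/p$. In $W_c(L^\flat)$ we expand
\[
\frac{[\bar G\,\bar d^{\,c-1}]}{G}=[\bar d]^{c-1}\Bigl(1+\frac{p\epsilon}{[\bar d]}\Bigr)^{-1}\prod_h\Bigl(1+\frac{pa_h}{[\bar h]}\Bigr)^{-1}
\]
by geometric series. Consider a term of degree $l_1$ in the first series and total degree $l_2$ in the others. It vanishes unless $l_1+l_2\leq c-1$. It has the form $[x]a$, with $a\in A_L$ and $\nu(x)\geq c-1-l_1-l_2/p$. This bound is at least $1/2$ unless $l_1=c-1$. Therefore
\begin{equation}\label{eq:expand}
[\bar G\,\bar d^{\,c-1}]/G=(-p\epsilon)^{c-1}+\sum[x]a,\qquad\text{with all }\nu(x)\geq1/2 .
\end{equation}

Let $\theta\in L^{\flat}$ be a nonzero element with
\[\nu(\theta)>-1/2\quad\text{and}\quad\nu(\theta)\geq\nu(b)-c-\gamma(j).\]
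By \eqref{eq:valG}, the element $\eta=[\theta(-\bar\epsilon)^{1-c}\,\bar G\,\bar d^{\,c-1}/b^\flat]$ lies in $A_L$. By \eqref{eq:expand}, $\eta[b^\flat]/G$ is the sum of $p^{c-1}[\theta]$ and terms $[x']a$ with $\nu(x')>0$. Those terms lie in $(\varphi-1)A_L$, since the sum of their Frobenius iterates converges. By Lemma \ref{lem:die}, the kernel contains a class with character $p^{c-1}[\theta]$. This is the Artin--Schreier character of $\theta$, composed with the inclusion $\Z/p\subset\Z/p^c$.

If $\nu(b)\leq c+\gamma(j)$, take $\theta\in\kappa_L$ with nonzero trace to $\F_p$. If the inequality is strict, take $\theta=\varpi^{-1/p^N}$ for large $N$. This has the same Artin--Schreier character as $\varpi^{-1}$, which is ramified.
\end{proof}

\subsection{The converse implications}

\begin{proof}[Proof of necessity in Theorems \ref{thm:main} and \ref{thm:stack}]
If $\nu(b)\leq c+\gamma(j)$, then \eqref{eq:reduce} is not injective. By Lemma \ref{lem:formal}(1), the functor $H^1(\Z/p^c(j))$ does not factor through reduction mod $b$.

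Suppose $\nu(b)<c+\gamma(w)$, and take the class with ramified character given by Proposition \ref{prop:kernel} for $j=w$. Classes in the image of
\[\beta\colon H^1(\Z/p^c(0)(\cO_L))\to H^1(\Z/p^c(w)(\cO_L))\]
are represented by elements of $\mu^wA_L$, so their characters are unramified. Our class is therefore nonzero in $H^1(\Z/p^c(w)(\cO_L)/\beta)$, and it dies over $\cO_L/b$. Lemma \ref{lem:formal}(1) applies again.

Finally, a factorization of $X\mapsto(X^{\Syn})_{p^c=\beta=0}$ gives a trivialization of $b$ by Lemma \ref{lem:formal}(2). By \eqref{eq:Psi}, it then gives a factorization of $\Z/p^c(*)/\beta$.
\end{proof}

\section{Consequences for the algebraic $K$-theory of $\cO_K/b$}\label{sec:K}

\begin{rec}\label{rec:K}
Let $i\geq1$.
\begin{enumerate}
\item The group $\K_{2i}(\cO/b)$ is a finite $p$-group. For $R=\cO$ or $\cO/b$, the complex $\Z_p(i+1)(R)$ lies in degrees $\leq2$, and $\K_{2i}(R;\Z_p)\cong H^2(\Z_p(i+1)(R))$ \cite[\S\S2.1--2.2]{AKN}.
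\item On a regular scheme flat over $\Z$, the \'etale sheaf $\Z/p^c(j)$ lies in degrees $\leq j$. Its map to the pushforward of $\Z/p^c(j)$ from the generic fiber is bijective on cohomology sheaves in degrees $<j$, and injective in degree $j$ \cite[Theorem 1.8]{BM}. In particular
\[H^0(\Z/p^c(i)(\cO))=H^0(K,\Z/p^c(i)),\qquad H^2(\Z_p(i+1)(\cO))=H^2(K,\Z_p(i+1)).\]
By local duality, the last group is cyclic of order $p^r$, with $r$ as in Theorem \ref{thm:K}.
\item For a finite extension $K'/K$, the transfer $\K_{2i}(\cO_{K'};\Z_p)\to\K_{2i}(\cO;\Z_p)$ is surjective. Indeed, the comparison with \'etale $K$-theory \cite{DF,HM,RW} identifies it with corestriction on $H^2(-,\Z_p(i+1))$, and $K$ has cohomological dimension $2$.
\end{enumerate}
\end{rec}

\subsection{Surjectivity}

\begin{lem}\label{lem:disc}
For $n\geq1$ and $j\geq0$, the complex $\F_p(j)(\cO[X_1,\dots,X_n])$ lies in degrees $\leq n+1$.
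\end{lem}

\begin{proof}
By \cite[Theorems 5.1 and 5.2]{AMMN}, the complex lies in degrees $\leq j+1$, and its $H^{j+1}$ agrees with that of the special fiber $\mathbb A^n_\kappa$. This settles the case $j\leq n$. It also settles $j=n+1$, since $\Omega^{n+1}_{\log}=0$ on $\mathbb A^n_\kappa$.

Let $j\geq n+2$, and let $M^l$ denote the $l$th sheaf of $\F_p(j)$-nearby cycles on $\mathbb A^n_\kappa$. Since $[K(\zeta_p):K]$ is prime to $p$, a transfer argument lets us assume $\zeta_p\in K$ when proving vanishing statements about nearby cycles. By Bloch--Kato \cite[Corollary 1.4.1]{BK}, $M^l$ then has a finite filtration with top quotient $\Omega^l_{\log}\oplus\Omega^{l-1}_{\log}$. The other graded pieces are $\Omega^{l-1}$ or $d\Omega^{l-1}\oplus d\Omega^{l-2}$, and these have no higher cohomology on an affine scheme. Thus $M^l=0$ for $l>n+1$. By Recollection \ref{rec:K}(2), our complex is the cohomology of the nearby cycles.

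The scheme $\mathbb A^n_\kappa$ has $p$-cohomological dimension at most $1$. So the only possible contribution above degree $n+1$ is
\[H^1(\mathbb A^n_\kappa,M^{n+1})=H^1(\mathbb A^n_\kappa,\Omega^n_{\log}).\]
This is the cokernel of $1-\mathrm C$ on $\Omega^n_{\kappa[X_1,\dots,X_n]}$, where $\mathrm C$ is the Cartier operator. That module has a basis of forms $X_1^{a_1}\cdots X_n^{a_n}\,d\log X_1\cdots d\log X_n$ with all $a_i\geq1$. The operator $\mathrm C$ either kills such a form or divides its exponents by $p$. Since $n\geq1$, it is locally nilpotent, and the cokernel vanishes.
\end{proof}

\begin{prop}\label{prop:surj}
The map $\K_{2i}(\cO;\Z_p)\to\K_{2i}(\cO/b)$ is surjective for $i\geq1$.
\end{prop}

\begin{proof}
Write $\cO/b=\cO\otimes^L_{\cO[X]}\cO$, with $X\mapsto0$ and $X\mapsto b$. The bar construction presents this ring as the geometric realization of the rings $\cO[X_1,\dots,X_n]$ for $n\geq0$. Apply $\F_p(i+1)$ and filter by skeleta. The zeroth graded piece is $\F_p(i+1)(\cO)$. For $n\geq1$, the $n$th is a summand of $\F_p(i+1)(\cO[X_1,\dots,X_n])[n]$, which lies in degrees $\leq1$ by Lemma \ref{lem:disc}.

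So the cofiber of $\Z_p(i+1)(\cO)\to\Z_p(i+1)(\cO/b)$ lies in degrees $\leq1$ modulo $p$. By $p$-completeness the same holds integrally, and the map is surjective on $H^2$.
\end{proof}

\subsection{The order}

\begin{proof}[Proof of Theorem \ref{thm:K}]
By Proposition \ref{prop:surj}, $\K_{2i}(\cO/b)$ is cyclic of order dividing $p^r$. It remains to show, for $1\leq c\leq r$, that its order is at least $p^c$ exactly when $\nu(b)\geq c+\gamma(i)$. We use throughout that $\K_{2i}(R;\Z_p)/p^c=H^2(\Z/p^c(i+1)(R))$ for the rings $R$ of Recollection \ref{rec:K}(1).

Suppose $\nu(b)\geq c+\gamma(i)$. Since $c\leq r$, there is a Bott class $\beta$ of weight $i$. The group $H^2(\Z/p^c(1)(\cO))$ vanishes, because $\cO$ has trivial Picard and Brauer groups. So the first map in
\[
\Z/p^c\cong H^2(\Z/p^c(i+1)(\cO))\to H^2(\Z/p^c(i+1)(\cO)/\beta)\to H^2(\Z/p^c(i+1)(\cO/b)/\beta)
\]
is injective. The second is injective by Theorem \ref{thm:main}(2) and Lemma \ref{lem:formal}(1). The composite factors through $\K_{2i}(\cO/b)/p^c$, which therefore has order at least $p^c$.

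Suppose $\nu(b)<c+\gamma(i)$. Proposition \ref{prop:kernel} gives a class in $H^1(\Z/p^c(i)(\cO_L))$ which has ramified character and dies over $\cO_L/b$. Syntomic cohomology mod $p^c$ preserves filtered colimits. So for some $K'=K(\zeta_{p^N})$ with $N\geq c$, there is a class $x\in H^1(\Z/p^c(i)(\cO_{K'}))$ with ramified character which dies over $\cO_{K'}/b$.

By local class field theory, a ramified character is nontrivial on the units. Hence some unit of $\cO_{K'}$ has a Kummer class $\lambda\in H^1(\Z/p^c(1)(\cO_{K'}))$ with $x\lambda\neq0$ in $H^2(K',\Z/p^c(i+1))$. The product $x\lambda$ is then a nonzero element in the kernel of
\[\Z/p^c\cong\K_{2i}(\cO_{K'};\Z_p)/p^c\longrightarrow\K_{2i}(\cO_{K'}/b)/p^c .\]
By Proposition \ref{prop:surj} for $K'$, the group $\K_{2i}(\cO_{K'}/b)$ is cyclic of order less than $p^c$.

Finally, $\cO_{K'}$ is finite free over $\cO$, so the transfer commutes with reduction mod $b$. By Recollection \ref{rec:K}(3) and Proposition \ref{prop:surj}, the transfer $\K_{2i}(\cO_{K'}/b)\to\K_{2i}(\cO/b)$ is surjective. So $\K_{2i}(\cO/b)$ also has order less than $p^c$.
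\end{proof}

\begin{rmk}
For $p=2$ we have $\gamma(1),\dots,\gamma(4)=1,2,\frac52,3$. The groups $\K_2,\K_4,\K_6,\K_8$ of $\Z/8$ therefore have orders $2,2,1,1$, in agreement with \cite[Figure 1]{AKN}.
\end{rmk}

\end{document}
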